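\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\renewcommand{\thepart}{\Roman{part}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}

\title{Sets with few distinct distances come from number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

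\begin{document}

\begin{abstract}
We classify, up to subpolynomial factors, the optimal configurations for the Erd\H{o}s distinct distances problem in every sufficiently high dimension. A set of $N$ points in $\R^d$ with $O(N^{2/d})$ distinct distances lies, in its entirety, in a box of $N^{1+o(1)}$ points built from a number field of degree $O(\log\log N)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How few distances can $N$ points in $\R^d$ determine, and what do the best configurations look like? Erd\H{o}s posed the first question in 1946 \cite{Erd46}. For $d\ge3$, a cubical piece of $\Z^d$ determines $O(N^{2/d})$ distances, and the conjecture was that no set improves on this by more than a constant factor. Following the planar theorem of Guth and Katz \cite{GK15} and the bounds of Solymosi and Vu \cite{SV08}, Tidor, Yu, and Zakharov \cite{TYZ26} obtained the correct exponent in $\R^3$. A recent preprint of OpenAI \cite{OAI26} proves the conjectured bound for every $d\ge3$.

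The second question is also due to Erd\H{o}s, who asked whether optimal planar sets must have ``lattice structure'' \cite{Erd86}. The belief that extremal configurations are lattice-like motivates \cite{TYZ26} as well, but the lower bounds above do not describe the sets that attain them. In this paper we give such a description in high dimensions. It has to include more than lattices, since every real number field supplies examples.

\begin{definition}
Let $F\subset\R$ be a number field with ring of integers $\cO_F$. For $T,R\ge1$, define
\begin{align*}
\cM_F(T,R)&=\{x\in\cO_F: |x|\le T,\ |\tau(x)|\le R\text{ for every embedding }\tau\neq\mathrm{id}\text{ of }F\text{ in }\mathbb C\},\\
\cH_F(T,R)&=\{x/m: x\in\cM_F(T,R),\ m\in\Z,\ 1\le m\le R\}.
\end{align*}
\end{definition}

The set $\cM_\Q(T,R)$ is an interval of integers. For other fields, $\cM_F(T,R)$ is a piece of a quasicrystal in the sense of Meyer \cite{Mey72}. A nonzero algebraic integer has norm at least $1$ in absolute value, so if $F$ has degree $n$ then
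\begin{equation}\label{eq:separated}
\cM_F(T,R)\text{ is $(2R)^{1-n}$-separated}\qquad\text{and}\qquad|\cM_F(T,R)|\le 3T(2R)^{n-1}.
\end{equation}
For fixed $F$ and large $T$, the cube $\cM_F(T,1)^d$ has on the order of $T^d$ points. Its squared distances lie in $\cM_F(4dT^2,4d)$, so there are $O(T^2)$ of them. Thus these cubes are optimal up to a constant factor. Our main result says that there are essentially no other examples.

\begin{theorem}\label{thm:main}
There is an absolute constant $d_0$ such that for every $d\ge d_0$ there exist $c,C>0$ with the following property. Let $N\ge C$ and $1\le K\le\exp(\log^cN)$, and put $R=\exp(\log^{2/3}N)$. Suppose that a set $P$ of $N$ points in $\R^d$ determines at most $KN^{2/d}$ distinct distances. Then there are a number field $F\subset\R$ of degree at most $C\log(K\log N)$ and positive numbers $q_1,\dots,q_d\in\cM_F(R,R)$ such that, after applying a similarity to $P$,
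\begin{equation}\label{eq:box}
P\subseteq\prod_{i=1}^d\sqrt{q_i}\cdot\cH_F(RN^{1/d},R).
\end{equation}
\end{theorem}

The converse holds up to subpolynomial factors. The squared distances of the box in \eqref{eq:box} lie in $\cH_F(R'N^{2/d},R')$ with $R'=R^{O(d)}$. By \eqref{eq:separated}, the box has at most $N^{1+o(1)}$ points and determines at most $N^{2/d+o(1)}$ distances.

No exceptional points are discarded in Theorem~\ref{thm:main}. This gives the following rigidity statement.

\begin{corollary}
In the setting of Theorem~\ref{thm:main}, all ratios of nonzero squared distances of $P$ lie in one number field of degree at most $C\log(K\log N)$. In particular, if a set of $N\ge C$ points in $\R^d$ has even one transcendental ratio of distances, then it determines more than $N^{2/d}\exp(\log^cN)$ distances.
\end{corollary}

It also follows from \eqref{eq:box} that all of $P$ is covered by $N^{1-1/d+o(1)}$ parallel lines.

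\subsection{Earlier work}
Previous published work on the structure problem concerns the plane; see the survey \cite{She14}. An argument of Szemer\'edi, which counts isosceles triangles, shows that a near-optimal planar set has $\Omega(\sqrt{\log N})$ collinear points. Lund, Sheffer, and de Zeeuw \cite{LSZ14} refined this by studying the multiplicities of perpendicular bisectors. Hanson \cite{Han16} and Roche-Newton \cite{RN16} found additive structure in Cartesian products with few distances. Mansfield and Passant \cite{MP22} proved a structure theorem for sets with few congruence classes of triangles.

\subsection{New ideas}
The proofs in \cite{GK15,TYZ26,OAI26} work in a space of rigid motions. We start instead from bisectors, as Szemer\'edi did. There are three main ingredients. The first is a bound on rich hyperplanes which, unlike that of Elekes and T\'oth \cite{ET05}, remains sharp for very rich hyperplanes. The second is a pair of opposing entropy estimates for a random simplex, which together force additive structure. The third converts this structure into an approximate symmetry under a dilation $x\mapsto\xi x$. We show that $\xi$ is algebraic with small conjugates, and we locate every point of $P$ in terms of $\Q(\xi)$.

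\section{Proof overview}

Write $M=N^{1/d}$, and ignore logarithmic factors in this section.

\subsection{Part I: rich hyperplanes}
In a lattice cube, the bisector of a typical pair contains $M^{d-2}$ points, and about $M^{d+2}$ hyperplanes are this rich. We prove the same upper bound for every set with $O(M^2)$ distances. We deduce a bound on the number of right prisms spanned by $P$.

\subsection{Part II: bisectors}
Lift $a\in\R^d$ to $a^*=(a,|a|^2)\in\R^{d+1}$. The bisector of $a$ and $b$ carries the same information as the direction of $b^*-a^*$. Few distances force bisectors to be rich, so by Part~I these differences have only $M^{d+2}$ directions. The three directions of a triangle are collinear, and the Szemer\'edi--Trotter theorem then limits the number of shapes of lifted simplices. On the other hand, two lifted simplices which are translates of each other form a right prism, so Part~I forces many translation classes. The two counts differ only by the scale of the simplex, and a sum-product argument shows that the scale takes few values. Hence the lifted differences form an approximate group. From this we place a large part of $P$ in an orthogonal grid whose sides have few sums and few sums of products.

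\subsection{Part III: number fields}
We use the ordering of $\R$ to find a number $\xi$ which almost preserves the sides of the grid. The pigeonhole principle bounds the degree and the Mahler measure of $\xi$. This puts a large part of $P$ in an arithmetic box. Each remaining point lies on many bisectors of that part, which pins down its coordinates.

\subsection{Remarks on lower dimensions}
The entropy argument needs simplices with many vertices and needs $d$ to be much larger than the number of vertices. We have not computed $d_0$, and the method says nothing for $d=2$ or $d=3$. We expect that for bounded $K$ both $R$ and the degree of $F$ can be taken to be bounded, but we do not prove this.

\section{Notation and tools}

Constants may depend on $d$ unless they are called absolute.

\begin{definition}
Let $K\ge1$. A set $P\subset\R^d$ of $N$ points is \emph{$K$-efficient} if its set $D$ of squared distances, including $0$, has size at most $KN^{2/d}$. We put $M=N^{1/d}$ and $L=K\log N$.
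\end{definition}

We write $X\lesssim Y$ for $X\le CY$, and $X\lessapprox Y$ for $X\le L^CY$. Exponents in a conclusion may depend on those in the hypotheses. We always assume that $N$ is large and that $M\ge L^C$ for as large a constant $C$ as we need. Both hold in the setting of Theorem~\ref{thm:main}.

\subsection{Geometry}
We use three results. The last is from a preprint, and it is invoked only in the proof of Corollary~\ref{cor:rich}.

\begin{theorem}[Szemer\'edi--Trotter \cite{ST83}]
For $n$ points in a real affine or projective space and $s\ge2$, the number of lines containing at least $s$ of the points is $O(n^2/s^3+n/s)$.
\end{theorem}

\begin{theorem}[Matou\v{s}ek \cite{Mat92}]\label{thm:partition}
For $2\le s<n$, any set of $n$ points in $\R^e$ can be split into parts of size at least $s$ and less than $2s$, each enclosed in a relatively open simplex, so that every hyperplane crosses $O_e((n/s)^{1-1/e})$ of the simplices. Here ``crosses'' means meets but does not contain.
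\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{OAI26}}]\label{thm:oai}
For each $e\ge3$ there is $c_e>0$ such that any $n\ge2$ points in $\R^e$ determine at least $c_en^{2/e}$ distinct distances.
\end{theorem}

\subsection{Additive combinatorics}
We write $nA$ for the $n$-fold sumset and $x\cdot A$ for a dilate or a set of dot products. We write $A\prec B$ if $A$ is covered by $\lessapprox1$ translates of $B$. An \emph{approximate group} is a finite symmetric set $G\ni0$ with $2G\prec G$. We use the Pl\"unnecke--Ruzsa inequalities, the Balog--Szemer\'edi--Gowers theorem, and Ruzsa's covering lemma as in \cite{TV06}. The last says that $A$ is covered by $|A+B|/|B|$ translates of $B-B$. If $G$ is an approximate group, $X\subseteq G$, and $\phi$ is linear, then comparing fibers gives
\begin{equation}\label{eq:fiber}
|X|\le|\phi(X)|\,|2G\cap\ker\phi|\qquad\text{and}\qquad|\phi(G)|\,|2G\cap\ker\phi|\le|3G|.
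\end{equation}
In particular $|X|\gtrapprox|G|$ implies $|\phi(X)|\gtrapprox|\phi(G)|$.

\begin{theorem}[{\cite{GGMT25,San12}}]\label{thm:freiman}
Let $B\subset\R$ be finite with $|2B|\le E|B|$, where $E\ge3$. With an absolute constant $C$, the following hold.
\begin{enumerate}
\item Some subset of $B$ of size at least $E^{-C}|B|$ has affine dimension at most $C\log E$ over $\Q$.
\item The set $2B-2B$ contains a symmetric generalized arithmetic progression of rank at most $C\log^CE$ and size at least $\exp(-C\log^CE)|B|$.
\end{enumerate}
\end{theorem}

\subsection{Entropy}
We write $H$ for Shannon entropy. The \emph{type} of a random variable $X$ is the integer $\lceil-\log p(X)\rceil$, where $p$ is its mass function; conditional types are defined likewise. The type has mean at most $H(X)+1$, and at most $e^\alpha$ values of $X$ have type $\alpha$. A nonnegative integer variable with mean $O(\log N)$ has entropy $O(\log\log N)$, so conditioning on a type changes the entropies below by $O(\log\log N)$.

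\part{Rich hyperplanes}

\section{Counting rich hyperplanes}

The bound of Elekes and T\'oth \cite{ET05} for nondegenerate hyperplanes containing $k$ of $n$ points is $O(n^d/k^{d+1}+n^{d-1}/k^{d-1})$. The second term is far too large for us. We replace it by terms that record how many points lie on smaller flats.

\begin{theorem}\label{thm:rich}
For $d\ge2$ there is $C$ such that the following holds. Let $Q\subset\R^d$ have $n\le N$ points, with at most $m_j$ on any $j$-flat. If $k\ge m_{d-2}\log^CN$, then the number of hyperplanes containing at least $k$ points of $Q$ is at most
\[\log^CN\cdot\max_{0\le j\le d-1}m_j\,n^{d-j}k^{j-d-1}.\]
\end{theorem}

\subsection{Sampling flats}
Fix $0<\eta\le1/10$. A finite nonempty subset $A$ of a flat $U$ is \emph{spread in $U$} if every proper subflat of $U$ contains at most $\eta|A|$ of its points. Any finite nonempty subset $A$ of a $j$-flat has a subset of size at least $\eta^j|A|$ which is spread in some subflat. Indeed, take a subflat of least dimension $i$ containing at least $\eta^{j-i}|A|$ points of $A$.

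\begin{lemma}\label{lem:sample}
For $0\le j<d$ there is a constant $C_j$, independent of $\eta$, with the following property. Let $Z\subset\R^d$ have $n\le N$ points. One can assign to each $x\in Z$ a list of at most $\log^{C_j}N$ lines through $x$, and a measure $\nu_x$ of mass at most $1$ on $j$-flats, so that whenever $A\subseteq Z$ is spread in a $j$-flat $U$, all but $\eta|A|\log^{C_j}N$ points $x\in A$ satisfy one of:
\begin{enumerate}
\item[(a)] $U$ contains a line from the list of $x$;
\item[(b)] $\nu_x(U)\ge(\eta/\log N)^{C_j}|A|^{j+1}/n^j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We induct on $j$. For $j=0$, let $\nu_x$ be the unit mass at $\{x\}$. Suppose $j\ge1$. We may assume $n\ge10$, as otherwise there are no spread sets.

Project $Z$ generically to $\R^{j+1}$. For each power of two $r$ with $2\le r\le n/2$, apply Theorem~\ref{thm:partition} with $s=\lfloor n/r\rfloor$. Let $Z_r(x)$ be the part containing $x$, and put $Z_1(x)=Z$. Then $2\le|Z_r(x)|\le2n/r$. Each $j$-flat spanned by points of $Z$ meets, without containing, $O(r^{j/(j+1)})$ parts at scale $r$.

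The list of $x$ contains, for each $r$, a line joining $x$ to another point of $Z_r(x)$. It also contains the lists given by induction for $Z_r(x)$ in every dimension $i<j$. To sample from $\nu_x$, choose $r\ge2$ and $i<j$ uniformly. Sample an $i$-flat from the measure given by induction for $x\in Z_r(x)$, add $j-i$ independent uniform points of $Z_{r/2}(x)$, and take the span if it is a $j$-flat.

Now let $A$ be spread in $U$, and put $k_r=\eta|A|r^{-j/(j+1)}$. Define sets $A=A_1\supseteq A_2\supseteq A_4\supseteq\cdots$ as follows. Start from $A_{r/2}$. As long as some part at scale $r$ and some proper subflat of $U$ share more than $k_r$ remaining points, delete from these points a \emph{piece} of size at least $\eta^jk_r$ which is spread in a proper subflat of $U$. Let $A_r$ be what remains. For every $r\ge1$,
\begin{equation}\label{eq:noconc}
\text{each proper subflat of $U$ contains at most $k_r$ points of $A_r$ in each part at scale $r$.}
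\end{equation}
Call $x$ \emph{exceptional} if for some $r$ we have $x\in A_r$, $Z_r(x)\not\subseteq U$, and $|A_r\cap Z_r(x)|<9k_r$. Each scale produces $O(r^{j/(j+1)}k_r)=O(\eta|A|)$ exceptional points.

Suppose $x\in A$ is not exceptional and fails (a). Then no $Z_r(x)$ lies in $U$. At the last scale the parts have fewer than $8$ points. If $x$ survived to that scale, then $k_r<1$ and the subflat $\{x\}$ would violate \eqref{eq:noconc}. So $x$ is deleted at some scale $r\ge2$, in a piece which is spread in an $i$-flat $U'\subsetneq U$. The pieces are disjoint. By induction, after discarding an acceptable fraction of each piece, the measure attached to $x\in Z_r(x)$ gives $U'$ mass at least
\[(\eta/\log N)^{C_i}(\eta^jk_r)^{i+1}(r/2n)^i.\]
Since $x\in A_{r/2}$ is not exceptional, \eqref{eq:noconc} shows that at least $8k_{r/2}\ge k_r$ points of $Z_{r/2}(x)$ lie in $U$ outside any given proper subflat. Hence the $j-i$ added points complete $U'$ to $U$ with probability at least $(k_rr/4n)^{j-i}$. As $k_r^{j+1}r^j=(\eta|A|)^{j+1}$, multiplying these bounds proves (b).
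\end{proof}

\subsection{Generic sections}
When (a) holds often, we lower the dimension using the next lemma. It is a form of Lov\'asz's description of generic hyperplane sections \cite{Lov77}.

\begin{lemma}\label{lem:section}
Take finitely many lines in $\R^d$ and a generic hyperplane $E$. The lines which meet any given $j$-flat $W\subseteq E$ lie in a union of $2^{j+1}$ flats of dimension at most $j+1$.
\end{lemma}

\begin{proof}
Use homogeneous coordinates, with $E=\ker h$. Suppose that the points where $\ell_0,\dots,\ell_m$ meet $E$ are minimally dependent. Choose bases $a_i,b_i$ of the $\ell_i$ with $h(a_i)=0$, $h(b_i)=1$, and $\sum a_i=0$. For any functional $g$, the kernel of $h+\eps g$ meets $\ell_i$ at $(1+\eps g(b_i))a_i-\eps g(a_i)b_i$. Since $h$ is generic, these points remain dependent for small $\eps$, with coefficients smooth in $\eps$. Differentiating at $0$ shows that $\sum g(a_i)b_i$ lies in the span $Y$ of the $a_i$. The vector $(g(a_i))_i$ can be any vector with sum zero, so $b_i-b_0\in Y$ for all $i$. Thus the lines span an $m$-flat. This flat is already spanned by $\ell_1,\dots,\ell_m$.

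Now choose a maximal independent set among the intersection points in $W$. It has at most $j+1$ elements. Every other intersection point in $W$ is minimally dependent with a subset of it, say of size $m$. Its line therefore lies in the $m$-flat spanned by the lines of that subset.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rich}]
We induct on $d$. The case $d=2$ follows from the Szemer\'edi--Trotter theorem, since we may assume $k\le m_1$. Let $d\ge3$, and let $\Lambda$ denote a power of $\log N$ which may change from line to line.

Let $\cF$ be the set of hyperplanes to be counted. Choose $\lceil k\rceil$ points of $Q$ on each $\Pi\in\cF$. These sets are spread for $\eta=(\log N)^{-C_{d-1}-1}$ if $C$ is large. Apply Lemma~\ref{lem:sample} with $Z=Q$ and $j=d-1$. At least a quarter of the chosen pairs $(x,\Pi)$ satisfy (a), or at least a quarter satisfy (b). In the latter case
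\[n\ge\sum_x\sum_\Pi\nu_x(\Pi)\ge\Lambda^{-1}|\cF|\,k\cdot k^d/n^{d-1},\]
which gives the term $j=0$.

In the former case, let each $x$ pick a line from its list at random. For some outcome, at least $|\cF|k/\Lambda$ of the pairs have the picked line inside $\Pi$. By dyadic pigeonholing, there are a number $s$ and a family of at most $n/s$ lines, each picked by between $s$ and $2s$ points, such that $|\cF|/\Lambda$ hyperplanes each contain at least $k'=k/(s\Lambda)$ lines of the family. Intersect with a generic hyperplane. By Lemma~\ref{lem:section}, each $j$-flat contains at most $m'_j=2^{j+1}m_{j+1}/s$ of the resulting points. If $C$ is large, the inductive hypothesis applies and gives
\[|\cF|\le\Lambda\max_{0\le j\le d-2}m'_j(n/s)^{d-1-j}(k')^{j-d}\le\Lambda\max_{0\le j\le d-2}m_{j+1}n^{d-1-j}k^{j-d}.\qedhere\]
\end{proof}

\section{Hyperplanes and prisms in efficient sets}

In this section $d\ge8$ and $P$ is $K$-efficient.

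\begin{corollary}\label{cor:rich}
There is $k_0$ with $2M^{d-2}\le k_0\lessapprox M^{d-2}$ such that every $(d-2)$-flat contains at most $k_0/2$ points of $P$, and the following holds. For $Q\subseteq P$ and $x\ge1/2$, the number of hyperplanes containing at least $xk_0$ points of $Q$ is
\[\lessapprox\frac{|Q|}N\,M^{d+2}x^{-d/2}.\]
\end{corollary}

\begin{proof}
Let $m_j$ be the largest number of points of $P$ on a $j$-flat. Theorem~\ref{thm:oai} gives $m_{d-2}\lessapprox M^{d-2}$, so we can choose $k_0$ such that Theorem~\ref{thm:rich} applies for all $k\ge k_0/2$. We may assume $x\le M^2$. The $j$-th term in that theorem is at most $(|Q|/N)(m_j/N)(M^2/x)^{d+1-j}$.

A point of a $j$-flat is determined up to two choices by its distances to $j$ affinely independent points of the flat. Hence $m_j\le2|D|^j\lessapprox M^{2j}$. Use this for $j\le d/2$, and use $m_j\le N$ for $j>d/2$.
\end{proof}

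The next lemma is a high-dimensional relative of the bound on right angles of Apfelbaum and Sharir \cite{AS05}. For $a\ne a'$, let $\Pi_{aa'}$ be the hyperplane through $a$ perpendicular to $a'-a$. Recall that $a^*=(a,|a|^2)$.

\begin{lemma}\label{lem:prism}
For integers $1\le k\le d/4-1$,
\[\sum_{a\ne a'\in P}|P\cap\Pi_{aa'}|^k\lessapprox N^2M^{(d-2)k}.\]
The same bound holds for the number of pairs of tuples $(a_0,\dots,a_k),(b_0,\dots,b_k)\in P^{k+1}$ with $a_i^*-a_0^*=b_i^*-b_0^*$ for all $i$.
\end{lemma}

\begin{proof}
Fix $1\le x\le M^2$ and put $s=x^{d/4}$. Consider the pairs for which $|P\cap\Pi_{aa'}|$ lies in $[xk_0,2xk_0)$. By Corollary~\ref{cor:rich}, there are $\lessapprox N^2x^{1-d/2}$ choices of $(a,\Pi_{aa'})$. Each choice determines the line $aa'$. So $\lessapprox sN^2x^{1-d/2}$ of these pairs span a line with at most $s$ points of $P$. A line contains at most $2|D|$ points, so by Szemer\'edi--Trotter the number of pairs on richer lines is $\lessapprox N^2/s+NM^2\lesssim N^2/s$. In total there are $\lessapprox N^2x^{1-d/4}$ pairs. Summing over dyadic $x$ proves the first claim.

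For the second claim, the equations say that $b_i=a_i+w$ for one vector $w$ with $w\cdot(a_i-a_0)=0$. If $w\ne0$, then every $a_i$ lies on $\Pi_{a_0b_0}$. The case $w=0$ contributes $N^{k+1}\le N^2M^{(d-2)k}$.
\end{proof}

\part{Bisectors}

\section{The entropy of a random simplex}\label{sec:entropy}

For $p\in\R^d$ define a linear functional on $\R^d\times\R$ by $\phi_p(u,z)=z-2p\cdot u$. Then
\[\phi_p(b^*-a^*)=|b-p|^2-|a-p|^2.\]
We may therefore identify the bisector of $a\ne b$ with the point $[b^*-a^*]$ of projective space. Lines in this space are pencils of hyperplanes. For $P_0\subseteq P$, let $t_p(P_0)$ be the number of squared distances from $p$ to $P_0$. The goal of this section is the following result.

\begin{proposition}\label{prop:entropy}
There is an absolute constant $d_0$ such that the following holds for $d\ge d_0$. Let $P$ be $K$-efficient, and let $P_0\subseteq P$ satisfy $|P_0|\gtrapprox N$ and $\sum_{p\in P}1/t_p(P_0)=2sk_0$ with $s\ge1$. Then:
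\begin{enumerate}
\item $s\lessapprox1$;
\item the pairs of $P_0$ have $\gtrapprox M^{d+2}$ distinct bisectors that contain at least $k_0$ points of $P$;
\item there is a set $\cX\subset\R^{d+1}$ of size $\lessapprox M^{d+2}$ such that $b^*-a^*$, $c^*-b^*$, and $c^*-a^*$ all lie in $\cX$ for $\gtrapprox N^3$ triples $(a,b,c)\in P^3$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:cell}
Every $K$-efficient set has a subset $P_0$ satisfying the hypotheses of Proposition~\ref{prop:entropy}.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:partition} to $P^*\subset\R^{d+1}$, making about $L^C$ parts. Spheres lift to hyperplanes, and at most one sphere centered at $p$ contains a given part. Averaging over $p$ and over the parts, we find a part $P_0$ for which the mean of $t_p(P_0)$ is at most $1+O(|D|L^{-C/(d+1)})$. For large $C$ this is at most $N/2k_0$. Now apply convexity.
\end{proof}

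We turn to the proof of Proposition~\ref{prop:entropy}. Let $\ell\ge8$ be an absolute constant, to be fixed at the end, and take $d_0$ large in terms of $\ell$.

\subsection{A random clique}
Let $W(a,b)$ be the number of $p\in P$ with $|p-a|=|p-b|$. Put $\omega(a,b)=W(a,b)/k_0$ if $W(a,b)\ge k_0$, and $\omega(a,b)=0$ otherwise. Note that $\omega\le M^2$. For a function $f\ge0$ on $P_0$, write $|f|=\sum f$. Applying Cauchy--Schwarz to the spheres about each $p$ gives $\sum f(a)f(b)W(a,b)\ge2sk_0|f|^2$. Hence $\sum f(a)f(b)\omega(a,b)\ge s|f|^2$.

As for cliques in locally dense graphs \cite{KNRS10}, this implies
\[T_m(f):=\sum_{a_1,\dots,a_m\in P_0}\prod_if(a_i)\prod_{i<j}\omega(a_i,a_j)\ge s^{\binom m2}|f|^m.\]
Indeed, $T_m(f)=\sum_af(a)T_{m-1}(f\omega(a,\cdot))$, so the bound follows by induction and Jensen's inequality. Take $f=1$ and $m=\ell$. Tuples with a repeated entry contribute at most $\ell^2M^{\ell^2}|P_0|^{\ell-1}$, which is less than half of the total.

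Sample \emph{distinct} points $a_0,\dots,a_{\ell-1}\in P_0$ with probability proportional to $\prod_{i<j}\omega(a_i,a_j)$. This sequence is exchangeable. Moreover,
\begin{equation}\label{eq:atoms}
\text{any $i$ of the points take prescribed values with probability at most }M^{\ell^2}|P_0|^{-i}.
\end{equation}
Put $\psi=\E\log\omega(a_0,a_1)\ge0$. The entropy of the sequence is at least
\[\ell\log|P_0|+\tbinom\ell2(\log s-\psi)-\log2.\]
It is also at most $\ell\log|P_0|$, so $\log s\le\psi+1$.

Let $\lambda=C\log L$, with $C$ large enough to absorb every polylogarithmic loss below. Define
\[\beta=(d+2)\log M,\qquad\Delta=\ell^2\psi+\lambda.\]
For the rest of this section, the constants in $O(\cdot)$ applied to $\Delta$, $\lambda$, or the quantity $\delta$ below are absolute: they depend on neither $d$ nor $\ell$. Any $i$ of the points have joint entropy at least $i\log N-\Delta$. Hence
\begin{equation}\label{eq:indep}
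\text{two disjoint groups of the points have mutual information at most }\Delta.
\end{equation}

\subsection{Shapes and translation classes}
Write $X_{ij}=a_j^*-a_i^*$, and let $\theta_{ij}$ be its first nonzero coordinate. For $1\le k<\ell$ define
\[h_k=H(X_{01},\dots,X_{0k}),\qquad f_k=H(X_{01}/\theta_{01},\dots,X_{0k}/\theta_{01}),\qquad\sigma=h_1-f_1.\]
Thus $f_1$ is the entropy of a bisector, and $\sigma\ge0$ is the entropy of $\theta_{01}$ given the bisector. The differences along any tree on $k+1$ of the indices have joint entropy $h_k$. By exchangeability, $h_k$ is concave in $k$. Each new vertex costs at most $H(X_{02}/\theta_{01}\mid X_{01}/\theta_{01})=f_2-f_1$, so
\begin{equation}\label{eq:book}
h_k\le h_1+(k-1)(f_2-f_1),\qquad f_k\le f_1+(k-1)(f_2-f_1).
\end{equation}

\begin{lemma}\label{lem:three}
Put $\eps=\beta-f_1$. Then
\[\eps\ge\tfrac d2\psi-\lambda,\qquad h_k\ge k\beta-3\Delta,\qquad f_2-f_1\le\beta-\eps/2+\lambda.\]
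\end{lemma}

\begin{proof}
For the first bound, condition on the dyadic size of $\omega(a_0,a_1)$ and apply Corollary~\ref{cor:rich}.

For the second, take two conditionally independent copies of $(a_0,\dots,a_k)$ given $(X_{01},\dots,X_{0k})$. Their joint entropy is at least $2(k+1)\log N-2\Delta-h_k$. By Lemma~\ref{lem:prism}, it is at most $2\log N+k(d-2)\log M+\lambda$.

For the third, note that no three lifted points are collinear. So the directions of $X_{01},X_{02},X_{12}$ are three distinct collinear points, and they determine $(X_{01},X_{02})/\theta_{01}$. Condition on their types $\alpha_1,\alpha_2,\alpha_3$. The directions then lie in sets of size at most $n_i=\min\{e^{\alpha_i},n_*\}$, where $n_*=L^CM^{d+2}$ bounds the number of hyperplanes with at least $k_0$ points. A pencil contains at most $2N/k_0\le M^2$ such hyperplanes, because its axis has at most $k_0/2$ points. A bisector arises from at most $N$ ordered pairs, so \eqref{eq:atoms} gives $n_i\ge M^4$.

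Consider the lines which carry a triple of distinct points and have about $s_i$ points of the $i$-th set. Their number is $\lesssim n_in_j/(s_is_j)$ for $i\ne j$. By Szemer\'edi--Trotter it is also $\lesssim n_i^2/s_i^3$ whenever $s_i\ge2$, since $s_i^2\le n_i$. Take geometric means of these bounds. The number of triples on these lines is
\[\lesssim\begin{cases}(n_1n_2n_3)^{2/3}&\text{if }s_1,s_2,s_3\ge2,\\ n_1^{1/2}(n_2n_3)^{3/4}&\text{if }s_1=1\text{ and }s_2,s_3\ge2,\\(n_1n_2)^{1/2}n_3&\text{if }s_1=s_2=1.\end{cases}\]
Up to symmetry these are all the cases, and each bound is at most $(n_1n_2n_3n_*)^{1/2}$. Sum over dyadic $s_i$ and average over the types. This gives $f_2\le\frac32f_1+\frac12\beta+\lambda$.
\end{proof}

Put $\delta=\sigma/\ell+\Delta$. Combining \eqref{eq:book} and Lemma~\ref{lem:three} for $k=\ell-1$ gives $\ell\eps/2\le\sigma+3\Delta+\ell\lambda$. Hence $|\eps|=O(\delta)$. Concavity gives, for $1\le k\le7$,
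\[h_k-h_1\ge\frac{k-1}{\ell-2}(h_{\ell-1}-h_1)\ge(k-1)\Big(\beta-\frac{\sigma+4\Delta}{\ell-2}\Big).\]
Together with \eqref{eq:book}, we obtain
\begin{equation}\label{eq:profile}
|\eps|=O(\delta),\qquad h_k=k\beta+\sigma+O(\delta)\quad(1\le k\le7),\qquad f_3\le3\beta+O(\delta).
\end{equation}

\subsection{The scale has little entropy}
It remains to bound $\sigma$. We use the Szemer\'edi--Trotter theorem on a grid, as in Elekes's sum-product argument \cite{Ele97}.

\begin{lemma}\label{lem:entropyST}
Let $U,V\in\R^{d+1}$, $\theta\in\R\setminus\{0\}$, and $Y$ be random variables taking $N^{O(1)}$ values, and put $\Sigma=U+\theta V$. Suppose that $\theta$ takes at most $T\le N$ values given $Y$, and that $\Pr[p(U\mid Y)\ge1/T]\le1/\log N$. Then
\[H(\theta,\Sigma\mid Y)+3H(U,V\mid\theta,\Sigma,Y)\le2H(U\mid Y)+2H(V\mid Y)+O(\log\log N).\]
\end{lemma}

\begin{proof}
After a generic linear projection we may assume $U,V\in\R$. Let $\alpha$ be the larger of $\lceil\log T\rceil$ and the type of $U$ given $Y$. Let $\alpha'$ be the type of $V$ given $Y$. By hypothesis, $\E(\alpha+\alpha')\le H(U\mid Y)+H(V\mid Y)+O(1)$.

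Given $(Y,\alpha,\alpha')$, the point $(U,V)$ lies in a Cartesian product of size at most $n=e^{\alpha+\alpha'}$. The pair $(\theta,\Sigma)$ describes a line through $(U,V)$ which is not parallel to an axis. Condition also on the power of two $\kappa$ such that this line has between $\kappa$ and $2\kappa-1$ points of the product. Then $\kappa^2\le n$. There are $\lesssim n^2/\kappa^3$ possible lines: for $\kappa\ge2$ this is Szemer\'edi--Trotter, and for $\kappa=1$ there are at most $nT\le n^2$. Each line allows fewer than $2\kappa$ values of $(U,V)$. Take logarithms and average.
\end{proof}

\begin{lemma}\label{lem:scale}
We have $\sigma=O(\delta)$.
\end{lemma}

\begin{proof}
Rename eight of the indices $1,2,3,4,1',2',3',4'$. Put $Z_i=X_{ii'}$, $Z=(Z_1,\dots,Z_4)$, and $\gamma=\beta-\sigma$. By \eqref{eq:indep} and \eqref{eq:profile}, for distinct $i,j\in\{1,2,3,4\}$ we have
\begin{align}
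H(X_{ij}\mid Z_i,Z_j)&\le h_3-2h_1+\Delta\le\gamma+O(\delta),\label{eq:one}\\
H(X_{12},X_{23},X_{34}\mid Z)&\ge h_7-4h_1\ge3\gamma-O(\delta).\label{eq:all}
\end{align}
Subtracting gives $H(X_{12},X_{34}\mid Z)\ge2\gamma-O(\delta)$. The vector
\[\Sigma=X_{12}+X_{34}=X_{14}+X_{32}\]
is a function of each of two pairs, and the two pairs together determine $(X_{12},X_{23},X_{34})$. By submodularity, \eqref{eq:one}, and \eqref{eq:all},
\[H(\Sigma\mid Z)\le4\gamma-3\gamma+O(\delta)=\gamma+O(\delta).\]

Now put
\[\theta=\theta_{33'},\qquad Y=(Z_1,Z_2,Z_3/\theta,Z_4/\theta),\qquad U=X_{12},\qquad V=X_{34}/\theta.\]
Then $\Sigma=U+\theta V$, and $(Y,\theta)$ is equivalent to $Z$. Clearly $H(\theta\mid Y)\le\sigma$. On the other hand, $H(\theta\mid Z_3/\theta,Z_4/\theta,V)=h_3-f_3$, and $(Z_1,Z_2,U)$ depends only on the other four points. So \eqref{eq:indep} and \eqref{eq:profile} give
\[H(\theta\mid Y,U,V)\ge h_3-f_3-\Delta\ge\sigma-O(\delta).\]
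It follows that $H(\theta\mid Y)\ge\sigma-O(\delta)$, and that $V$ and $\theta$ have mutual information $O(\delta)$ given $Y$. With \eqref{eq:one}, this shows that $H(U\mid Y)$ and $H(V\mid Y)$ are both at most $\gamma+O(\delta)$.

We check the hypotheses of Lemma~\ref{lem:entropyST} with $T=2|D|$. A vector $X_{ij}$ is determined up to sign by its direction and by $|a_i-a_j|^2\in D$. So $\theta$ takes at most $T$ values given $Y$, and each $Z_i$ takes $\lessapprox M^{d+4}$ values. For each value of $Z$, at most $T$ values of $U$ have $p(U\mid Y)\ge1/T$. The eight points are determined by $Z,U,a_1,a_3,a_4$. Hence $\lessapprox M^{7d+18}$ tuples have $p(U\mid Y)\ge1/T$. By \eqref{eq:atoms}, their total probability is $\lessapprox M^{\ell^2+18-d}$, which is small enough.

The left side in Lemma~\ref{lem:entropyST} equals
\[H(\theta\mid Y)+3H(X_{12},X_{34}\mid Z)-2H(\Sigma\mid Z)\ge\sigma+4\gamma-O(\delta).\]
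The right side is at most $4\gamma+O(\delta)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
Lemma~\ref{lem:scale} says that $\sigma\le C_0(\sigma/\ell+\Delta)$ for an absolute constant $C_0$. Fix $\ell\ge\max\{8,2C_0\}$. Then $\sigma,\delta=O(\Delta)$, and so
\[\tfrac d2\psi-\lambda\le\eps=O(\ell^2\psi+\lambda).\]
For $d_0$ large this forces $\psi=O(\lambda)$. Thus $\psi$, $\Delta$, $\sigma$, and $|\eps|$ are all $\lesssim\log L$.

Claim (1) follows from $\log s\le\psi+1$, and claim (2) from $f_1=\beta-\eps$. For (3), let $\cX$ consist of the values of $X_{01}$ whose conditional probability, given their direction, is at least $e^{-10\sigma-1}$. Then $|\cX|\le e^{10\sigma+1}n_*\lessapprox M^{d+2}$. By Markov's inequality, $X_{01},X_{12},X_{02}$ all lie in $\cX$ with probability at least $7/10$. Since $H(a_0,a_1,a_2)\ge3\log N-\Delta$, this event contains $\gtrapprox N^3$ triples.
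\end{proof}

\section{From bisectors to grids}

From now on $d\ge d_0$ and $P$ is $K$-efficient. The output of Part~II is the following.

\begin{proposition}\label{prop:grid}
In suitable orthonormal coordinates, there are approximate groups $A_1,\dots,A_d,S\subset\R$ and sets $B_i\subseteq2A_i$, with $|A_i|\lessapprox M$, $|B_i|\gtrapprox M$, and $|S|\lessapprox M^2$, such that:
\begin{enumerate}
\item a translate of $A_1\times\dots\times A_d$ contains $\gtrapprox N$ points of $P$;
\item $x\cdot A_i\prec S$ for every $x\in B_i$.
\end{enumerate}
\end{proposition}

\subsection{Few dot products}

\begin{lemma}\label{lem:G}
There are an approximate group $G\subset\R^{d+1}$ and a set $P_1\subseteq P$ with $|G|\lessapprox M^{d+2}$, $|P_1|\gtrapprox N$, and $P_1^*-P_1^*\subseteq G$.
\end{lemma}

\begin{proof}
Take $\cX$ from Proposition~\ref{prop:entropy} and Lemma~\ref{lem:cell}. Delete the elements with fewer than $L^{-C}M^{d-2}$ representations as $b^*-a^*$ with $a,b\in P$. For large $C$ this destroys at most half of the triples. By Lemma~\ref{lem:prism} with $k=2$ and Cauchy--Schwarz, the remaining triples give $\gtrapprox M^{2d+4}$ distinct pairs $(X,X')\in\cX^2$ with $X+X'\in\cX$. The Balog--Szemer\'edi--Gowers theorem gives $\cX'\subseteq\cX$ with $|\cX'|\gtrapprox M^{d+2}$ and $|\cX'-\cX'|\lessapprox M^{d+2}$. Then $G=\cX'-\cX'$ is an approximate group. There are $\gtrapprox N^2$ pairs with $b^*-a^*\in\cX'$. Fix a point $a$ in the most such pairs, and let $P_1$ be the set of corresponding points $b$.
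\end{proof}

\begin{lemma}\label{lem:dot}
There are approximate groups $A\subset\R^d$ and $S\subset\R$ and a set $B\subseteq A$ such that $P_1-P_1\subseteq A$, $|B|\gtrapprox|A|$, $|S|\lessapprox M^2$, and $w\cdot A\prec S$ for every $w\in B$.
\end{lemma}

\begin{proof}
The set $P_1$ is $L^C$-efficient; let $k_1$ be its threshold from Corollary~\ref{cor:rich}. Apply Lemma~\ref{lem:cell} and Proposition~\ref{prop:entropy}(2) to $P_1$. We obtain a family $\cF$ of $\gtrapprox M^{d+2}$ bisectors of pairs of $P_1$, each containing at least $k_1$ points of $P_1$.

Let $Q$ consist of the $\lceil N/L^{C'}\rceil$ points of $P_1$ which lie on the most members of $\cF$. If $C'$ is large, Corollary~\ref{cor:rich} shows that at most half of the members of $\cF$ contain $k_1/2$ points of $Q$. So some point of $P_1\setminus Q$ lies on $\gtrapprox M^d$ members, and hence so does every $p\in Q$. This gives $|G\cap\ker\phi_p|\gtrapprox M^d$. By \eqref{eq:fiber}, the approximate group $S_p=\phi_p(G)$ has size $\lessapprox M^2$ for every $p\in Q$.

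Let $D_p\subseteq D$ be the set of squared distances from $p$ to $P_1$. It lies in a translate of $S_p$. Proposition~\ref{prop:entropy}(1), with $P_0=P_1$, gives $\sum_{p\in P}1/|D_p|\lessapprox M^{d-2}$. So half of the points $p\in Q$ have $|D_p|\gtrapprox M^2$. Since $|D|\lessapprox M^2$, Cauchy--Schwarz gives $p_0\in Q$ and $Q'\subseteq Q$ with $|Q'|\gtrapprox N$ such that $E_p=D_p\cap D_{p_0}$ has size $\gtrapprox M^2$ for all $p\in Q'$. For such $p$ we have $|S_p+E_p|\le|2S_p|\lessapprox|E_p|$, and so
\[S_p\prec E_p-E_p\subseteq S_{p_0}.\]

Let $A$ be the projection of $G$ to $\R^d$, and put $B=Q'-Q'$ and $S=\frac12\cdot S_{p_0}$. For $p,p'\in Q'$,
\[2(p-p')\cdot A=(\phi_{p'}-\phi_p)(G)\subseteq S_{p'}-S_p\prec S_{p_0}.\]
Finally, Lemma~\ref{lem:prism} with $k=1$ and Cauchy--Schwarz show that $(Q')^*-(Q')^*$ has size $\gtrapprox M^{d+2}\gtrapprox|G|$. By \eqref{eq:fiber}, its projection $B$ has size $\gtrapprox|A|$.
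\end{proof}

\subsection{Short vectors}
In a lattice cube, a short vector has only about $M$ dot products. We find such vectors by a version of Solymosi's use of nearest neighbors \cite{Sol05}.

\begin{lemma}\label{lem:short}
Let $V\subseteq\R^d$ be a subspace of dimension $j\ge1$ which contains $n\gtrapprox M^j$ points of $2A$. Then some unit vector $e\in V$ has $|e\cdot A|\lessapprox1+M^2n^{-1/j}$.
\end{lemma}

\begin{proof}
Choose an integer $\kappa\lessapprox1$ such that $w\cdot 2A$ is covered by $\kappa$ translates of $S$ for every $w\in B$. Apply Theorem~\ref{thm:partition} to the $n$ points in $V$ with $s=\kappa+1$.

Put $m=\lceil L^CM^2n^{-1/j}\rceil$. Let $\eta$ be the $m$-th smallest nonnegative element of $2S$, or the largest element if there are fewer than $m$. Then $S$ is covered by $1+|3S|/m$ closed intervals of length $\eta$. In the second case one interval suffices. In the first case, elements of $S$ more than $\eta$ apart give disjoint translates of $2S\cap[0,\eta]$ inside $3S$.

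Fix $w\in B$. The values $w\cdot u$ at our $n$ points lie in $\kappa(1+|3S|/m)$ intervals of length $\eta$. Take the level sets of $u\mapsto w\cdot u$ just outside the endpoints of these intervals. They cross $\lesssim\kappa(1+|3S|/m)n^{1-1/j}$ simplices, which is less than half of all the simplices if $C$ is large. On an uncrossed part, all the values lie in one interval, and two of them lie in the same translate of $S$. So each uncrossed part contains distinct $u,u'$ with
\[w\cdot(u-u')\in2S\cap[-\eta,\eta].\]
This set has at most $2m$ elements. Each part contains $\lessapprox1$ pairs, so one pair $u,u'$ works for $\gtrapprox|B|\gtrapprox|A|$ vectors $w$. By \eqref{eq:fiber}, $|(u-u')\cdot A|\lessapprox m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:grid}]
Put $M_1=|A|^{1/d}\gtrapprox M$. We choose orthonormal vectors $e_d,e_{d-1},\dots,e_1$ with
\[|e_i\cdot A|\lessapprox1+M^2/M_1\lessapprox M_1.\]
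Suppose that those with $i>j$ have been chosen. By the pigeonhole principle, their orthogonal complement contains at least $|A|/\prod_{i>j}|e_i\cdot A|\gtrapprox M_1^j$ points of $2A$. Lemma~\ref{lem:short} then provides $e_j$.

Put $A_i=e_i\cdot A$. Since $M_1^d\le\prod|A_i|\lessapprox(1+M^2/M_1)^d$, we have $M_1\lessapprox M$. Thus $|A_i|\lessapprox M$, and (1) holds because $P_1-P_1\subseteq A$.

Put $B_i=\{x:xe_i\in B-B\}$. As $B\subseteq\prod A_i$ and $|B|\gtrapprox M^d$, some line parallel to $e_i$ contains $\gtrapprox M$ points of $B$. So $|B_i|\gtrapprox M$. If $xe_i=w-w'$ with $w,w'\in B$, then $x\cdot A_i\subseteq w\cdot A-w'\cdot A\prec S$.
\end{proof}

\part{Number fields}

\section{An arithmetic box}

We now assume the hypotheses of Theorem~\ref{thm:main}. Doubling $K$, we may take $P$ to be $K$-efficient. In this part, $\Lambda$ and $\Omega$ denote quantities with
\[\Lambda\le\exp(\log^CL),\qquad\Omega\le\exp(\sqrt{\log N}\log^CL),\]
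where $C$ may change from one appearance to the next. We choose $c$ so small that $\log^CL\le\log^{1/6}N$ for each of the finitely many $C$ that occur. In particular $\Omega\le R$. The relations $\prec_\Lambda$ and $\prec_\Omega$ mean covering by $\Lambda$ and by $\Omega$ translates.

Take the sets from Proposition~\ref{prop:grid}. Each $B_i$ has doubling $\lessapprox1$. Apply both parts of Theorem~\ref{thm:freiman} in turn. This gives a symmetric progression $\Gamma_i\subseteq2B_i-2B_i$ of rank at most $r$, where $1\le r\le\log^CL$, such that
\[M/\Lambda\le|\Gamma_i|\le\Lambda M,\qquad\dim_\Q\operatorname{span}_\Q\Gamma_i\lesssim\log L.\]
The sumset $m\Gamma_i$ is covered by $m^r$ translates of $\Gamma_i$. Ruzsa's lemma gives $A_i\prec_\Lambda\Gamma_i$. Each element of $2\Gamma_i$ is a sum of eight elements of $\pm B_i$, and $\Gamma_i\subseteq8A_i$, so
\begin{equation}\label{eq:product}
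x\cdot\Gamma_i\prec S\qquad\text{for every }x\in2\Gamma_i.
\end{equation}

\subsection{An approximate dilation symmetry}
Put $h=\lceil\exp(\sqrt{\log N})\rceil$.

\begin{lemma}\label{lem:xi}
There is a real number $\xi\ge h/\Lambda$ such that, for every $i$, the set $\xi\cdot\Gamma_i$ is covered by $\Lambda h$ translates of $\Gamma_i$.
\end{lemma}

\begin{proof}
Write $S[\eta]=2S\cap[-\eta,\eta]$. The part of a translate of $S$ lying in an interval of length $\eta$ is contained in a translate of $S[\eta]$. It follows that $S[\eta]$ is an approximate group.

Fix $i$ and write $\Gamma=\Gamma_i$. Let $T$ be the largest element of $\Gamma$, and let $x_1<x_2<\cdots$ be the positive elements of $2\Gamma$. We claim that for $1\le m\le h$,
\begin{equation}\label{eq:bottom}
x_m\cdot\Gamma\prec S[x_mT]\qquad\text{and}\qquad|S[x_mT]|\le\Lambda mM.
\end{equation}
The first statement follows from \eqref{eq:product}. For the second, \eqref{eq:product} gives $\Gamma'\subseteq\Gamma$ of size at least $M/\Lambda$ such that $T\cdot\Gamma'$ lies in a translate of $S$. An interval of length $x_m$ contains at most $m+1$ elements of $\Gamma$. So $\Gamma'$ has $M/(\Lambda m)$ elements $\gamma$ which are more than $2x_m$ apart. The sets $T\gamma+S[x_mT]$ are disjoint and lie in a translate of $3S$. This proves \eqref{eq:bottom}.

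Put $\xi=x_h/x_1$, computed for $i=1$. By \eqref{eq:bottom}, both $x_1\cdot\Gamma_1$ and $x_h\cdot\Gamma_1$ are covered by $\Lambda$ translates of $S[x_hT]$. Hence $|\Gamma_1+\xi\cdot\Gamma_1|\le\Lambda h|\Gamma_1|$, and Ruzsa's lemma gives the required covering for $i=1$. The set $2\Gamma_1$ is covered by $2^r$ translates of the $x_1$-separated set $\Gamma_1$. So $h\le2^r(\xi+1)$, which gives $\xi\ge h/\Lambda$.

Finally, let $\eta$ be the largest of the $d$ numbers $x_1T$. By \eqref{eq:bottom} with $m=1$, we have $|S[\eta]|\le\Lambda M$, and each of the $d$ sets $x_1\cdot\Gamma_i$ is covered by $\Lambda$ translates of $S[\eta]$. By Ruzsa's lemma the reverse coverings hold too. So each $\Gamma_i$ and a suitable dilate of $\Gamma_1$ are covered by $\Lambda$ translates of one another. The covering of $\xi\cdot\Gamma_1$ therefore transfers to every $i$.
\end{proof}

Fix $\kappa$ with $h\le\kappa\le\Lambda h$ such that $\kappa$ translates suffice in Lemma~\ref{lem:xi}. Let $J$ be the largest integer with $\kappa^J<\min_i|\Gamma_i|$. Then
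\[\sqrt{\log N}/(3d)\le J\le\sqrt{\log N},\qquad M/\Omega\le h^J\le\Lambda M.\]
The next lemma is in the spirit of results on sums of dilates, such as \cite{KL06}.

\begin{lemma}\label{lem:alg}
There are $y_1,\dots,y_d>0$ with $\xi^jy_i\in2\Gamma_i$ for $0\le j\le J$. The number $\xi$ is algebraic of degree $\lesssim\log L$, and $\xi\le\Lambda h$. Its other conjugates, and the leading coefficient $a$ of its minimal polynomial over $\Z$, have absolute value at most $\Lambda$.
\end{lemma}

\begin{proof}
Starting from $\gamma_0\in\Gamma_i$, write successively $\xi\gamma_{j-1}=\gamma_j+s_j$, where $\gamma_j\in\Gamma_i$ and $s_j$ is one of $\kappa$ fixed shifts. Since $\kappa^J<|\Gamma_i|$, two starting points $\gamma_0>\gamma_0'$ produce the same $s_1,\dots,s_J$. Then $y_i=\gamma_0-\gamma_0'$ satisfies $\xi^jy_i=\gamma_j-\gamma_j'\in2\Gamma_i$.

The numbers $\xi^jy_1$ lie in a $\Q$-vector space of dimension $\lesssim\log L$, which is less than $J$. This bounds the degree of $\xi$.

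Put $m=\lceil\kappa e^{15dr}\rceil$. The sums $\sum_{j=0}^Jc_j\xi^jy_1$ with integers $0\le c_j\le m$ lie in $2m(J+1)\Gamma_1$. This sumset has size at most
\[(2m(J+1))^r\Lambda\kappa^{J+1}\le e^{4r\sqrt{\log N}}\kappa^{J+1}<m^{J+1}.\]
So two of the sums coincide. Thus $\xi$ is a root of a nonzero integer polynomial of degree at most $J$ whose coefficients are bounded by $m$. By Landau's inequality, this polynomial has Mahler measure at most $m\sqrt{J+1}\le\Lambda h$. The minimal polynomial divides it, so
\[|a|\prod_\tau\max\{1,|\tau(\xi)|\}\le\Lambda h,\]
where $\tau$ runs over the embeddings of $\Q(\xi)$. The remaining claims follow, since the identity embedding contributes $\xi\ge h/\Lambda$.
\end{proof}

\subsection{Constructing the box}
Put $F=\Q(\xi)$ and $\cM=\cM_F$. As $F$ has degree $\lesssim\log L$, \eqref{eq:separated} shows that $\cM(T,\Omega)$ is $1/\Omega$-separated and has at most $\Omega T$ elements.

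\begin{proposition}\label{prop:box}
There are positive $q_1,\dots,q_d\in\cM(\Omega,\Omega)$ such that, after applying a similarity, at least $N/\Omega$ points of $P$ lie in
\[\cB=\prod_{i=1}^d\sqrt{q_i}\cdot\cM(\Omega M,\Omega).\]
\end{proposition}

\begin{proof}
Define
\[Y_j=\Big\{\sum_{l<j}c_l\xi^l:c_l\in\Z,\ 0\le c_l\le\xi-1\Big\}\subset[0,\xi^j].\]
These sums are distinct, so $|Y_j|=\lfloor\xi\rfloor^j$. Both $\lfloor\xi\rfloor^J$ and $\xi^J$ lie between $M/\Omega$ and $\Omega M$. We may take $a>0$. Since $a\xi\in\cO_F$, Lemma~\ref{lem:alg} shows that
\begin{equation}\label{eq:digits}
a^{2J}z\in\cM(\Omega(1+|z|),\Omega)\qquad\text{for all }z\in Y_{2J}-Y_{2J}.
\end{equation}
The set $y_i\cdot Y_J$ lies in the sumset $2J\lceil\xi\rceil\Gamma_i$, so $y_i\cdot Y_J\prec_\Omega\Gamma_i$. By Ruzsa's lemma,
\begin{equation}\label{eq:cover}
A_i\prec_\Lambda\Gamma_i\prec_\Omega y_i\cdot(Y_J-Y_J).
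\end{equation}

It remains to compare the $y_i$. We have $Y_{2J}=Y_J+\xi^J\cdot Y_J$. Applying \eqref{eq:product} with $x=y_i$ and with $x=\xi^Jy_i$ gives $y_i^2\cdot Y_{2J}\prec_\Omega S$. Let $y$ be the largest $y_i$. For each $i$, the expression $y_i^2z-y^2z'$ takes at most $\Omega M^2$ values as $z,z'$ range over $Y_{2J}$. Some value is taken by $M^2/\Omega$ pairs. These pairs have distinct $z\in[0,\Omega M^2]$, so two of them satisfy $0<z_1-z_2\le\Omega$. Then $y_i^2(z_1-z_2)=y^2(z_1'-z_2')$, and $0<z_1'-z_2'\le\Omega$ because $y_i\le y$.

By \eqref{eq:digits}, we can therefore write $y_i^2/y^2=u_i'/u_i$ with positive $u_i,u_i'\in\cM(\Omega,\Omega)$. Put $u=u_1\cdots u_d$ and $q_i=u^2u_i'/u_i$. Then $q_i\in\cM(\Omega,\Omega)$ and $y_i=(y/u)\sqrt{q_i}$. Dilate $\R^d$ by $ua^{2J}/y$. By \eqref{eq:digits} and \eqref{eq:cover}, the grid of Proposition~\ref{prop:grid} is now covered by $\Omega$ translates of $\cB$. One of them contains $N/\Omega$ points of $P$.
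\end{proof}

\section{The remaining points}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Normalize $P$ as in Proposition~\ref{prop:box}, and put $P_2=P\cap\cB$. The sumset $3\cB$ has between $N/\Omega$ and $\Omega N$ points, and its squared distances lie in $\cM(\Omega M^2,\Omega)$. So it is $\Omega$-efficient.

For nonzero $u\in2\cB$, let $\rho(u)=|2\cB\cap u^\perp|$. For each $b\in\cB$, the points $b$ and $b+u$ lie in $3\cB$, and $\Pi_{b,b+u}$ contains at least $\rho(u)$ points of $3\cB$. Applying Lemma~\ref{lem:prism} to $3\cB$ with $k=2$ and dividing by $|\cB|$, we get
\begin{equation}\label{eq:rho}
\sum_{u\in2\cB\setminus\{0\}}\rho(u)^2\le\Omega M^{3d-4}.
\end{equation}

Fix any $p\in P$. By Cauchy--Schwarz, at least $|P_2|^2/|D|-|P_2|\ge M^{2d-2}/\Omega$ ordered pairs of distinct points $b,b'\in P_2$ are equidistant from $p$. Let $U\subseteq2\cB$ be the set of their differences $u=b'-b$. Given $u$, the point $b$ is confined to a hyperplane perpendicular to $u$, so $u$ arises at most $\rho(u)$ times. By \eqref{eq:rho} and Cauchy--Schwarz, $|U|\ge M^d/\Omega$. For each $u\in U$,
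\begin{equation}\label{eq:pin}
2p\cdot u=|b'|^2-|b|^2\in\cM(\Omega M^2,\Omega).
\end{equation}

Fix $i$, and write the $i$-th coordinate of $p$ as $\sqrt{q_i}\,z$. Some line parallel to the $i$-th axis contains $M/\Omega$ points of $U$. Their $i$-th coordinates lie in $\sqrt{q_i}\cdot\cM(\Omega M,\Omega)$, and $\cM(\Omega M,\Omega)$ is $1/\Omega$-separated. Take the closest pair and the farthest pair among these points. This gives $\sqrt{q_i}\,xe_i$ and $\sqrt{q_i}\,x'e_i$ in $U-U$, where
\[0\ne x\in\cM(\Omega,\Omega)\qquad\text{and}\qquad|x'|\ge M/\Omega.\]
By \eqref{eq:pin}, both $2q_ixz$ and $2q_ix'z$ lie in $\cM(\Omega M^2,\Omega)$. Since $q_i\ge1/\Omega$, the second containment gives $|z|\le\Omega M$.

Put $v=2q_ix$, a nonzero element of $\cM(\Omega,\Omega)$. Let $m$ be the absolute value of its norm. Then $1\le m\le\Omega$. Up to sign, $m/v$ is the product of the other conjugates of $v$, so it lies in $\cM(\Omega,\Omega)$. Hence $mz=(m/v)(vz)$ is an algebraic integer of $F$ whose other conjugates are at most $\Omega$ in absolute value. Also $|mz|\le\Omega M$. As $\Omega\le R$, we conclude that $z\in\cH_F(RN^{1/d},R)$.

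This holds for every coordinate of every point $p\in P$, which proves \eqref{eq:box}. The degree bound is given by Lemma~\ref{lem:alg}.
\end{proof}

\end{document}
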